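\documentclass[12pt]{article}

\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{fullpage,hyperref}
\usepackage{algorithm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title{Replacing Any Mediator with\\ Almost Polynomial Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how much $n$ players must communicate in order to do without a trusted mediator, when they may collude and no cryptographic assumptions are made. The standard protocols pay for every multiplication gate in a circuit for the mediator, and most mediators need exponentially many gates. Beaver, Feigenbaum, Kilian and Rogaway showed in 1990 that polynomial communication suffices for every function of $n$ bits if coalitions have size $O(\log n)$. Whether it suffices for large coalitions is a long-standing open problem.

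We give two protocols, each of which works for \emph{every} function. The first has polynomial communication and is perfectly secure against coalitions of size $n^{1-o(1)}$. Against passive coalitions it needs only a constant number of rounds. The second is statistically secure up to the optimal thresholds, $n/2$ and $n/3$, and sends $n^{(\log\log n)^{O(1)}}$ bits. It follows that the mediator of any finite Bayesian game can be replaced by coalition-resistant cheap talk whose length is almost polynomial in the length of the players' types and actions.
\begin{flushright}
\emph{``But who will guard the guards themselves?''}\\ - Juvenal
\end{flushright}
\end{abstract}

\section{Introduction}

A mediator collects private information from the players of a game and gives each of them private advice. Auctions, lotteries and the reconstruction of a shared secret can all be described in this way. Secure multiparty computation lets the players take over the mediator's job, and with an honest majority it does so without any computational assumption~\cite{BGW,CCD,RB}.

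The cost of doing so is much less well understood. Dani, Movahedi and Saia~\cite{DMS} gave a mechanism with very low communication for one mediator, the one that reconstructs a secret. They asked for low-communication mechanisms for general computation and for other mediators, and for mechanisms that resist coalitions. For an arbitrary mediator one cannot hope for their logarithmic bounds: even without privacy, most functions force some player to communicate a nearly linear number of bits~\cite{BJPY}. The natural goal is therefore polynomial communication. The standard protocols miss this goal by an exponential factor, because their communication grows with the size of a circuit for the mediator.

In this paper we show that this dependence on circuit size can be removed at an almost polynomial price, even when coalitions are as large as possible.

\subsection{The Problem}

There are $n$ players, joined by synchronous private channels. Each holds a part of an input $x\in\zo^\ell$ and should receive a designated part of $f(x)$. The function $f:\zo^\ell\to\zo^\ell$ is public and arbitrary. There is no trusted setup. Local computation is free, and we count the total number of bits sent.

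A coalition of at most $t$ players is fixed before the execution, with full knowledge of the protocol. A \emph{passive} coalition follows the protocol and pools what it sees. An \emph{active} coalition may behave arbitrarily. We use the usual definition of security by simulation. A protocol is \emph{secure with error $\eta$} if every behavior of the coalition can be matched by a behavior of the same kind towards a trusted party who evaluates $f$. Here matched means that, on every input, the two joint distributions of the coalition's output and the other players' outputs are within statistical distance $\eta$. In particular, the coalition cannot stop the others from getting their outputs. Security is \emph{perfect} if $\eta=0$.

The basic case is $\ell=n$, with one input bit for each player. The question, as put by Ishai and Kushilevitz~\cite{IK04}, is whether every $f$ can then be computed with $\poly(n)$ communication and $t=\Omega(n)$, and whether a constant number of rounds is enough.

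\subsection{Related Work}

The protocols of Ben-Or, Goldwasser and Wigderson~\cite{BGW} and of Chaum, Cr\'epeau and Damg\aa rd~\cite{CCD} tolerate passive coalitions with $t<n/2$ and active ones with $t<n/3$. Rabin and Ben-Or~\cite{RB} tolerate active coalitions with $t<n/2$, given a broadcast channel. These thresholds cannot be improved at any cost. The use of such protocols by rational players was studied by Halpern and Teague~\cite{HT} and by Abraham, Dolev, Gonen and Halpern~\cite{ADGH}. All of these protocols evaluate a circuit, so for most $f$ they send $2^{\Omega(\ell)}$ bits.

Beaver, Feigenbaum, Kilian and Rogaway~\cite{BFKR}, building on~\cite{BF}, avoided circuits by evaluating a polynomial for $f$ along a random curve. When $\ell=n$ they obtain polynomial communication for $t=O(\log n)$. We know of no published protocol that reaches $t=n^{\Omega(1)}$ with polynomial communication. Ishai and Kushilevitz~\cite{IK04} tied the problem to private information retrieval (PIR)~\cite{CGKS}. Beimel, Ishai, Kumaresan and Kushilevitz~\cite{BIKK} used PIR to improve the cost of arbitrary functions in several two-player models.

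The work closest to ours is that of Ball, Podolskii and Prior~\cite{BPP}. They show that players with shared randomness can reveal any $f(x)$ to a referee, and nothing else, using $\ell^{O(\log\ell)}$ bits. They obtain the same bound for two-server PIR on a database of $2^\ell$ bits. These guarantees hold against a referee who colludes with no player, or against a single server. Their main idea is to lower the degree of a polynomial by means of masked products and a polynomial that is flat at the valid inputs. Lemma~\ref{lem:stage} below is a version of that idea, with an error-correcting code in place of their correlation lemma.

We borrow several other ideas. Algorithm~\ref{alg:shift} is essentially the transformation of Barkol, Ishai and Weinreb~\cite{BIW} from private to $c$-private PIR. Random committees are due to Bracha~\cite{Bra}. Recursive emulation of players is due to Hirt and Maurer~\cite{HM}, and Cohen et al.~\cite{CDI} combined it with threshold formulas. Turning a gap in entropy into a test for uniformity, by repetition and hashing, is a technique from pseudorandomness and statistical zero knowledge~\cite{HILL,GSV}. Checking a polynomial on a random line comes from multi-prover proofs~\cite{BFL}. We prove what we need from these works. The only protocols used as black boxes are those of Proposition~\ref{prop:mpc}.

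\subsection{Our Results}

Our first result raises the coalition size at polynomial cost from $O(\log n)$ to $n^{1-o(1)}$.

\begin{theorem}\label{thm:poly}
Fix $\epsilon\in(0,1)$. Let $N=n+\ell$ be sufficiently large, and let $t\le n/2^{(\log N)^\epsilon}$. Every function $f$ has the following two protocols, each of which sends $\poly(N)$ bits.
\begin{itemize}
\item A protocol that is perfectly secure against active coalitions of size $t$.
\item A constant-round protocol that is perfectly secure against passive coalitions of size $t$.
\end{itemize}
\end{theorem}

Our second result reaches the optimal thresholds at a slightly superpolynomial cost.

\begin{theorem}\label{thm:linear}
Let $\kappa\ge1$ and $N=n+\ell+\kappa\ge16$. Every function $f$ has a protocol that sends $N^{(\log\log N)^{O(1)}}$ bits and is secure with error $2^{-\kappa}$, in each of the following settings.
\begin{itemize}
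\item Passive coalitions with $t<n/2$.
\item Active coalitions with $t<n/3$, or with $t<n/2$ given a broadcast channel.
\item Passive coalitions with $t\le\theta n$, for any fixed $\theta<1$, given ideal oblivious transfer between each pair of players. Each transfer counts as communication.
\end{itemize}
\end{theorem}

We do not obtain polynomial communication and a linear threshold together, so the question of~\cite{IK04} is not completely settled. Theorem~\ref{thm:poly} misses the threshold by a subpolynomial factor, and Theorem~\ref{thm:linear} has $(\log\log N)^{O(1)}$ in the exponent in place of a constant.

The consequence for games is as follows. The terms are defined in Section~\ref{sec:games}.

\begin{theorem}\label{thm:game}
Consider any $n$-player Bayesian game with $b$-bit types and actions and utilities in $[0,1]$, and any $t$-resilient mediator for it.
\begin{itemize}
\item Suppose that the mediator tosses at most $r$ fair coins, and that $N=n(b+r+1)$ and $t$ are as in Theorem~\ref{thm:poly}. Then cheap talk with $\poly(N)$ bits implements the mediator exactly, as a $t$-resilient equilibrium.
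\item Suppose that $t<n/3$, or that $t<n/2$ and there is a broadcast channel. Let $N=nb+\kappa\ge16$. Then cheap talk with $N^{(\log\log N)^{O(1)}}$ bits implements the mediator to within $2^{-\kappa}$, as a $t$-resilient $2^{-\kappa}$-equilibrium.
\end{itemize}
\end{theorem}

\subsection{Our Approach}

The players can cheaply emulate a trusted \emph{client} who does only simple computations. Any hard computation must be done in the clear by a single player, acting as a \emph{server}. The task is to split the evaluation of $f$ into queries so that those seen by a coalition reveal nothing. The random curve of~\cite{BFKR} does this when about a $1/\ell$ fraction of the servers are corrupt. We therefore build virtual servers that are corrupt with polynomially small probability.

A server evaluates a public function of its query, so it can be replaced by a group of servers who evaluate that function privately. Each such replacement raises the length of the queries to a constant power. The difficulty is to get a large gain in reliability from very few replacements.

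We first show that $O(\log m)$ servers can evaluate any function of $m$ bits, with queries of polynomial length, so that no single server learns anything. With $(\log m)^{O(c)}$ servers we can then tolerate $c$ corruptions, and \emph{the exponent of the query length does not depend on $c$}. If servers are corrupt with probability $2^{-\lambda}$, we can afford $c$ of order $\lambda/\log\log m$, and the group fails with probability $2^{-\Omega(c\lambda)}$. Thus one replacement nearly squares $\lambda$. A constant number of replacements take $\lambda$ from $(\log N)^\epsilon$ to $\log N$, which gives Theorem~\ref{thm:poly}.

Squaring starts to work only when $\lambda$ exceeds a multiple of $\log\log N$. To get there from a constant fraction of corrupt players, we need a group of constant size. We build one with two servers. One server supplies bits whose entropy depends slightly on the value of the function. The other sees only a hash of these bits and decides whether the entropy is high or low. In all, $O(\log\log\log N)$ replacements suffice, which gives Theorem~\ref{thm:linear}.

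\subsection{Paper Organization}

Section~\ref{sec:prelim} sets up the model of a client and servers. Section~\ref{sec:alg} describes the algorithm for sublinear coalitions, and Section~\ref{sec:analysis} proves Theorem~\ref{thm:poly}. Section~\ref{sec:linear} extends the algorithm to linear coalitions and proves Theorems~\ref{thm:linear} and~\ref{thm:game}. Section~\ref{sec:conclusion} lists open problems.

\section{Notation and Preliminaries}\label{sec:prelim}

We write $\log$ for the logarithm to base 2 and $H$ for the binary entropy function. Distances between distributions are statistical distances. For a vector $u$ and a set of indices $T$, we put $u_T=\prod_{i\in T}u_i$. We identify $\zo$ with $\F_2$, and write $\F_4=\{0,1,\omega,\omega+1\}$. A function $g:\zo^m\to\zo$ is represented by a unique multilinear polynomial $\tilde g$ over $\F_2$, which we may evaluate in any field of characteristic 2. In each such field we fix an $\F_2$-linear map $\pi$ to $\F_2$ with $\pi(1)=1$.

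\subsection{Lookup Protocols}

A \emph{lookup protocol} for a function $g$ is a Boolean circuit, run by the client, with input $x$ and with uniformly random bits. Besides ordinary gates it may contain \emph{calls}. A call names a server and a public Boolean function $\phi$. It sends the values $y$ of its input wires to that server, who should answer $\phi(y)$. The gates are evaluated in a fixed order. The \emph{size} of the protocol is its number of wires. The \emph{view} of a set $B$ of servers is the list of queries sent to its members.

We use two notions of safety.
\begin{itemize}
\item The set $B$ is \emph{$\eta$-safe} if there is a distribution $\D$ such that, for every $x$, when all answers are honest, the pair (view of $B$, output) is within $\eta$ of $(\D,g(x))$.
\item A protocol is \emph{one-round} if no query depends on an answer and the output depends only on the answers. In such a protocol, $B$ is \emph{perfectly safe} if the distribution of its view does not depend on $x$, and the output is $g(x)$ whatever the members of $B$ answer.
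\end{itemize}
A perfectly safe set is $0$-safe. The following classical results allow the players to emulate the client. See~\cite{CDN} for a textbook treatment of circuits with intermediate inputs and outputs.

\begin{proposition}\label{prop:mpc}
Consider a trusted party who evaluates a randomized Boolean circuit of size $S$, and who may, along the way, send wire values privately to players and read bits from them. The players can emulate this party with $\poly(S,n,\kappa)$ bits of communication:
\begin{enumerate}
\item perfectly, against passive coalitions with $t<n/2$ or active ones with $t<n/3$~\cite{BGW};
\item with error $2^{-\kappa}$, against active coalitions with $t<n/2$, given broadcast~\cite{RB};
\item perfectly, against all passive coalitions, given ideal oblivious transfer~\cite{GMW}.
\end{enumerate}
In addition, a function whose output bits have Boolean formulas of total size $S$ can be computed with $\poly(S,n)$ bits in a constant number of rounds, with perfect security against passive coalitions with $t<n/2$~\cite{IK02}.
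\end{proposition}

\subsection{Game Theoretic Concepts}\label{sec:games}

In a Bayesian game the players' private types are drawn from a known joint distribution, and each player chooses an action. Utilities depend on all types and actions. A \emph{mediator} maps each profile of reported types to a distribution on action profiles, and privately recommends to each player its own action.

Following~\cite{ADGH}, a strategy profile is a \emph{$t$-resilient $\eta$-equilibrium} if no coalition of at most $t$ players, sharing all its information, has a deviation that raises the expected utility of one of its members by more than $\eta$. We omit $\eta$ when it is zero. A mediator is $t$-resilient if reporting truthfully and obeying is a $t$-resilient equilibrium.

In \emph{cheap talk} there is no mediator, and the players exchange messages before they act. A cheap talk strategy profile \emph{implements} the mediator to within $\eta$ if, for every type profile, its distribution on actions is within $\eta$ of the mediator's.

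\section{Algorithm for Sublinear Coalitions}\label{sec:alg}

We treat the output bits of $f$ separately. Fix one of them, $g:\zo^\ell\to\zo$. We build a lookup protocol for $g$ whose servers are the $n$ players. Throughout, $N$ is assumed to be large.

\subsection{The Delegation Tree}\label{sec:tree}

A \emph{$(k,c)$-gadget} is a rule that gives, for a Boolean function, a lookup protocol with $k$ servers that is meant to be safe for every set of at most $c$ of them. A \emph{delegation tree} is a rooted tree with one gadget for each level above the leaves. A vertex on a level with a $(k,c)$-gadget has $k$ children.

Every gadget that we use has size polynomial in $N$ and in its input length $m$. Fix an integer constant $a\ge4$ such that all these sizes are at most $\max\{m,N\}^{a-2}$, and put
\[
S_i=N^{a^{i+1}}.
\]
The tree defines a sequence of lookup protocols for $g$. The protocol $\Pi_0$ is the root's gadget applied to $g$, and its servers are the children of the root. To obtain $\Pi_{i+1}$ from $\Pi_i$, we first pad every query with zeros to length $S_i$. We then replace each call to a vertex $v$ by the gadget of $v$, applied to the function of that call. The replacement uses fresh random bits, and its servers are the children of $v$. By induction $\Pi_i$ has size at most $S_i$, since $S_i+S_i(S_i+S_i^{a-2})\le S_i^a$.

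The servers of the last protocol are the leaves, and we assign each leaf to a player. Given a coalition, we call a leaf \emph{bad} if it is assigned to a member. A vertex with a $(k,c)$-gadget is bad if more than $c$ of its children are bad. All other vertices are \emph{good}.

\subsection{Our Algorithm}

Algorithm~\ref{alg:basic} makes $K$ queries, each of which is uniformly distributed. Algorithm~\ref{alg:shift} uses it to make $K^c$ queries, any $c$ of which are independent of the input. Algorithm~\ref{alg:curve} is the random curve of~\cite{BF,BFKR}. None of the three depends on the function being evaluated. We will show that, in each case, every Boolean function of the input is the XOR of suitable one-bit answers to the queries.

\begin{algorithm}[ht]
\caption{\emph{BasicQueries}$(x)$, for $x\in\zo^m$ and $K\ge20\ln m+2$}\label{alg:basic}
\begin{enumerate}
\item Choose $\rho=(\rho_1,\dots,\rho_K)$ uniformly. Each block is a pair $(\alpha,\beta)\in\zo^m\times\F_4^{m\times m}$.
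\item For a block $(\alpha,\beta)$, define $\tau(x,\alpha,\beta)=(x\oplus\alpha,\,v)$, where, in $\F_4$,
\[
u_i=x_i+\alpha_i+\omega,\qquad v_{ij}=u_i\alpha_j+\beta_{ij}\qquad(1\le i,j\le m).
\]
\item For $j=1,\dots,K$, the query $Q_j(x,\rho)$ is $\rho$ with its $j$th block replaced by $\tau(x,\rho_j)$.
\end{enumerate}
\end{algorithm}

\begin{algorithm}[ht]
\caption{\emph{ShiftQueries}$(x,c)$}\label{alg:shift}
\begin{enumerate}
\item If $c=0$, return the single query $x$.
\item Choose $\sigma\in\zo^m$ and $\rho$ uniformly.
\item For $j=1,\dots,K$, run \emph{ShiftQueries}$(\sigma,c-1)$ with fresh random bits, and put $Q_j(x\oplus\sigma,\rho)$ in front of each query that it returns. These queries form \emph{group} $j$.
\item Return the queries of all $K$ groups.
\end{enumerate}
\end{algorithm}

\begin{algorithm}[ht]
\caption{\emph{CurveQueries}$(x,c)$}\label{alg:curve}
Let $\F$ be the smallest field of characteristic 2 with more than $mc+1$ elements.
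\begin{enumerate}
\item Choose $r_1,\dots,r_c\in\F^m$ uniformly.
\item For each of $mc+1$ fixed nonzero elements $z\in\F$, return the query $x+\sum_{i=1}^c z^ir_i$.
\end{enumerate}
\end{algorithm}

The \emph{shift gadget} and the \emph{curve gadget} with threshold $c$ run the corresponding algorithm $2c+1$ times independently, and send every query to a different server. They take the XOR of the answers in each run and output the majority of the results. They have $(2c+1)K^c$ and $(2c+1)(mc+1)$ servers, respectively.

In all shift gadgets we use $K=\lceil15\log^2N\rceil$, and we put
\[
\Lambda=4\lceil\log(3K)\rceil=O(\log\log N).
\]
For an integer $\mu\ge2$, let $\mu_i=\mu^{2^i}$, and let $D\ge0$ be the least integer with $\mu_D\Lambda\ge4\log N$. The tree $\T(\mu)$ has the curve gadget with threshold $n$ at its root. The next $D$ levels have shift gadgets with thresholds $2\mu_{D-1},\dots,2\mu_0$, from top to bottom. We call the vertices at depth $D+1$ the \emph{base vertices}. For now they are the leaves.

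Let us check that these parameters are admissible. We have $D\le\lceil\log\log\log N\rceil$, so $a^D\le\log N$. Every input to a shift gadget therefore has length $m\le2^{\log^2N}$, and $K\ge20\ln m+2$ as required. For $i<D$, the shift gadget with threshold $c=2\mu_i$ has
\begin{equation}\label{eq:width}
(2c+1)K^c\le(3K)^c\le2^{\mu_i\Lambda/2}\le N^2
\end{equation}
servers. Its queries have length at most $cK(m+2m^2)+m$. Hence its size is bounded by a fixed polynomial in $m$ and $N$.

Algorithm~\ref{alg:players} is the protocol that the players run.

\begin{algorithm}[ht]
\caption{Protocol for the Players}\label{alg:players}
The delegation tree and the assignment of its leaves are known to everyone.
\begin{enumerate}
\item The players emulate the client by Proposition~\ref{prop:mpc}, and give it their inputs.
\item For each output bit of $f$, the client runs the lookup protocol defined by the tree, with fresh random bits. Each player answers the calls to the leaves assigned to it.
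\item The client sends each output bit to the player who should receive it.
\end{enumerate}
\end{algorithm}

\section{Analysis of Algorithm for Sublinear Coalitions}\label{sec:analysis}

We begin with the algebraic step. A server who sees $\tau$ can remove a constant fraction of the degree of any polynomial. What is left is a polynomial that can be written down without knowing $x$.

\begin{lemma}\label{lem:stage}
Let $P$ be a multilinear polynomial over $\F_4$ in $m$ variables, of degree $s\ge1$. There is a function $A$, and for each $(\alpha,\beta)$ there is a multilinear polynomial $P_{\alpha,\beta}$ of degree at most $19s/20$, such that
\[
P(x)=A(\tau(x,\alpha,\beta))+P_{\alpha,\beta}(x)\qquad\text{for all }x\in\zo^m.
\]
\end{lemma}
\begin{proof}
Let $d=\lceil s/20\rceil$. Note that $\tau$ determines $u$, and that every $u_i$ is nonzero. Substituting $x_i=u_i+\alpha_i+\omega$ gives
\begin{equation}\label{eq:expand}
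P(x)=\sum_{|T|+|J|\le s}\gamma_{T,J}\,u_T\,\alpha_J,
\end{equation}
where the coefficients depend only on $P$. Call a term \emph{high} if $|T|>s-d$.

Fix a high term. Then $|J|\le d-1<s/20$ and $|T|>19s/20$, so $d-1<|T|/19$. We claim that there is a matrix $G\in\F_2^{T\times J}$ that maps every nonzero vector to a vector of weight at least $2d-1$. Indeed, a uniformly random matrix fails with probability at most
\[
2^{|J|}\cdot2^{-|T|}\sum_{i\le2d-2}\binom{|T|}{i}\le2^{(1/19-1+H(2/19))|T|}<1,
\]
since $H(2/19)<1/2$. Fix such a $G$. Let $\Psi:\zo^T\to\zo$ be the indicator of the Hamming ball of radius $d-1$ around the image of the all-ones vector. Let $w=G(\alpha_j)_{j\in J}$. By the choice of $G$, the function $\Psi$ takes the value $\alpha_J$ at every point within distance $d-1$ of $w$.

Expand $\tilde\Psi$ around $w$. By M\"obius inversion in characteristic 2,
\[
\tilde\Psi(w+Z)=\sum_{I\subseteq T}\Delta_IZ_I,\qquad\Delta_I=\sum_{I'\subseteq I}\Psi(w\oplus\mathbf 1_{I'}).
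\]
Thus $\Delta_\emptyset=\alpha_J$, and $\Delta_I=2^{|I|}\alpha_J=0$ whenever $1\le|I|\le d-1$.

From $\tau$ one can compute, for each $i\in T$,
\[
y_i=u_i^{-1}\sum_{j\in J}G_{ij}v_{ij}=w_i+u_i^{-1}b_i,\qquad\text{where }b_i=\sum_{j\in J}G_{ij}\beta_{ij}.
\]
It follows that
\begin{equation}\label{eq:flat}
u_T\,\alpha_J=u_T\,\tilde\Psi(y)+\sum_{I\subseteq T,\ |I|\ge d}\Delta_I\,b_I\,u_{T\setminus I}.
\end{equation}
The first term on the right is a function of $\tau$. The sum is a multilinear polynomial in $u$ of degree at most $s-d$, whose coefficients depend only on $\alpha$ and $\beta$.

Substitute \eqref{eq:flat} for every high term of \eqref{eq:expand}, and let $A$ collect the terms $\gamma_{T,J}u_T\tilde\Psi(y)$. The rest is a multilinear polynomial in $u$ of degree at most $s-d$, determined by $P$, $\alpha$ and $\beta$. Writing $u_i=x_i+\alpha_i+\omega$ turns it into the required polynomial in $x$.
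\end{proof}

In~\cite{BPP} a single referee performs every stage of the degree reduction, and the hidden randomness grows by a polynomial factor at each stage. Here each stage has its own server, who may be told the randomness of the earlier stages. This keeps the queries short.

\begin{lemma}\label{lem:basic}
Let $K\ge20\ln m+2$. For every $x$ and $j$, the query $Q_j(x,\rho)$ is a uniform string of $K(m+2m^2)$ bits. For every $g:\zo^m\to\zo$ there are Boolean functions $g_1,\dots,g_K$ such that
\[
g(x)=\bigoplus_{j=1}^Kg_j(Q_j(x,\rho))\qquad\text{for all }x\text{ and }\rho.
\]
\end{lemma}
\begin{proof}
For fixed $x$, the map $(\alpha,\beta)\mapsto\tau(x,\alpha,\beta)$ is a bijection. This gives the first claim.

Let $P_0=\tilde g$. If $P_{j-1}$ is not constant, apply Lemma~\ref{lem:stage} to it with the block $\rho_j$, and write
\[
P_{j-1}(x)=A_j(\tau(x,\rho_j))+P_j(x).
\]
If $P_{j-1}$ is constant, let $A_j$ be that constant and let $P_j=0$. The degree of $P_j$ is at most $me^{-j/20}$, so $P_{K-1}$ is constant and $P_K=0$. Hence $g(x)=\sum_jA_j(\tau(x,\rho_j))$. The function $A_j$ is determined by $g$ and $\rho_1,\dots,\rho_{j-1}$, so the $j$th summand is a function of $Q_j(x,\rho)$. Applying $\pi$ to the identity finishes the proof.
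\end{proof}

\begin{lemma}\label{lem:gadgets}
In the shift gadget and in the curve gadget with threshold $c$, every Boolean function $g$ has answer functions for which all sets of at most $c$ servers are perfectly safe.
\end{lemma}
\begin{proof}
The runs are independent, and $c$ servers can spoil at most $c$ of the $2c+1$ runs. So it is enough to show two things about a single run: $g(x)$ is the XOR of functions of the individual queries, and the distribution of any $c$ queries does not depend on $x$.

For \emph{CurveQueries}, any $c$ queries are jointly uniform, because the corresponding Vandermonde matrix is invertible. The restriction of $\tilde g$ to the curve has degree at most $mc$. Its value $g(x)$ at zero is therefore a fixed linear combination of the values of $\tilde g$ at the queries. Apply $\pi$ to each term.

For \emph{ShiftQueries} we use induction on $c$. The case $c=0$ is trivial. Write $g^\sigma(x')=g(x'\oplus\sigma)$ and $q_j=Q_j(x\oplus\sigma,\rho)$. Lemma~\ref{lem:basic} gives
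\[
g(x)=g^\sigma(x\oplus\sigma)=\bigoplus_j(g^\sigma)_j(q_j).
\]
Every server in group $j$ knows $q_j$, and so knows the function $\sigma\mapsto(g^\sigma)_j(q_j)$. By induction, its value is the XOR of suitable answers from that group.

Now consider at most $c$ queries. Suppose that they all lie in one group $j$. Then they are a randomized function of $(q_j,\sigma)$, and this pair is uniform for every $x$. Otherwise each group contains at most $c-1$ of them. Given $\sigma$ and $\rho$, the parts that come from the recursive calls are independent across groups, and by induction they have a fixed distribution. The remaining parts are functions of $(x\oplus\sigma,\rho)$, which is uniform for every $x$.
\end{proof}

Next we show that safety passes down the tree. We allow a small error, for use in Section~\ref{sec:linear}.

\begin{lemma}\label{lem:tree}
Consider a delegation tree with the curve gadget at its root, and a coalition for which the root is good.
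\begin{enumerate}
\item If all other gadgets are shift gadgets, the final protocol is one-round and the coalition is perfectly safe.
\item Suppose that in every other $(k,c)$-gadget, on inputs of length $m$, all sets of at most $c$ servers are $2^{-m}$-safe. Then the coalition is $2^{-3N}$-safe.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $B_i$ be the set of bad servers of $\Pi_i$. Since the root is good, $B_0$ is perfectly safe. In the final protocol, the bad servers are exactly the leaves held by the coalition.

For the first part, suppose that $B_i$ is perfectly safe in $\Pi_i$, and condition on all queries of $\Pi_i$. A call to a good vertex is replaced by a protocol that returns the correct answer whatever $B_{i+1}$ does, and that shows $B_{i+1}$ an independent sample from a fixed distribution. A call to a bad vertex shows $B_{i+1}$ a randomized function of a query in the view of $B_i$, and its answer does not affect the output. So $B_{i+1}$ is perfectly safe in $\Pi_{i+1}$, which is again one-round.

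For the second part, suppose that $B_i$ is $\eta$-safe. We change the replaced calls of $\Pi_{i+1}$ one at a time. At a good vertex, we use the correct answer and draw the view from the distribution $\D$ in the definition of safety. At a bad vertex, we keep the view and use the correct answer. Each change moves the joint distribution of view and output by at most $2^{-S_i}$. In the second case this is because the empty set is safe, so the gadget errs with probability at most $2^{-S_i}$.

After all the changes, the execution is that of $\Pi_i$, and the view of $B_{i+1}$ is a randomized function of the view of $B_i$. Hence $B_{i+1}$ is $(\eta+S_i2^{-S_i})$-safe. The $S_i$ are distinct integers of size at least $N^4$, so the errors sum to at most $2^{-3N}$.
\end{proof}

It remains to make the root good for all coalitions at once. The next lemma contains the squaring step.

\begin{lemma}\label{lem:assign}
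Consider $\T(\mu)$, possibly with further levels below its base vertices. Assign the leaves to players independently and uniformly. Suppose that, for every coalition of size at most $t$, each base vertex is bad with probability at most $2^{-\mu\Lambda}$. Then, with probability at least $1/2$, the root is good for every such coalition.
\end{lemma}
\begin{proof}
Fix a coalition. The children of a vertex are bad independently, since their subtrees are disjoint. If each child is bad with probability at most $p$, then a vertex with a $(k,c)$-gadget is bad with probability at most $\binom{k}{c+1}p^{c+1}\le(kp)^{c+1}$.

Take a vertex with the shift gadget of threshold $2\mu_i$, and suppose that $p\le2^{-\mu_i\Lambda}$. By \eqref{eq:width}, it is bad with probability at most
\[
\bigl(2^{-\mu_i\Lambda/2}\bigr)^{2\mu_i}=2^{-\mu_i^2\Lambda}=2^{-\mu_{i+1}\Lambda}.
\]
By induction, each child of the root is bad with probability at most $2^{-\mu_D\Lambda}\le N^{-4}$. The root has $(2n+1)(\ell n+1)\le N^4/2$ children and threshold $n$. It is therefore bad with probability at most $2^{-n-1}$. A union bound over at most $2^n$ coalitions completes the proof.
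\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Use $\T(\mu)$ with $\mu=\lceil(\log N)^{\epsilon/2}\rceil$. For large $N$ we have $\mu\Lambda\le(\log N)^\epsilon$, so a randomly assigned leaf is bad with probability at most $t/n\le2^{-\mu\Lambda}$. Fix an assignment given by Lemma~\ref{lem:assign}. By Lemma~\ref{lem:tree}, every coalition of size at most $t$ is perfectly safe. Moreover $D\le\lceil\log(2/\epsilon)\rceil$ is a constant, so the lookup protocol has size at most $S_D=\poly(N)$.

Suppose first that the client in Algorithm~\ref{alg:players} is trusted. Once the inputs have been submitted, the outputs are correct whatever the coalition answers, and its queries have a fixed distribution. A simulator passes the submitted inputs to the party who evaluates $f$, samples the queries, and hands over the outputs. This simulation is perfect. Since $t<n/3$ for large $N$, Proposition~\ref{prop:mpc} gives the first protocol.

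For the second protocol, note that the client acts twice: it computes all queries, and later it computes the outputs from the answers alone. Each of its random bits can be the XOR of one bit from each player. The queries of the curve gadget are $\F_2$-linear in the input and the random bits. Each query bit of a shift gadget depends on a constant number of its input bits and random bits. Each output is obtained from the answers by a constant number of layers of parity and majority gates. Parity and majority have formulas of polynomial size, so both of the client's computations do as well. We apply the last part of Proposition~\ref{prop:mpc} to each of them.
\end{proof}

\subsection{Some Remarks}

\subsubsection{Private Information Retrieval}

The queries above do not depend on $g$. The lookup protocol is therefore a one-round PIR scheme for a database of $2^\ell$ bits, with $n$ servers and $\poly(n,\ell)$ communication. It remains private and correct when $n/2^{(\log N)^\epsilon}$ servers collude and lie.

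\subsubsection{A Note on Computation}

The answer functions may take exponential time to evaluate, even when $f$ is easy. Our results concern communication only. The assignment of leaves comes from the probabilistic method, but it does not depend on $f$, it is public, and one assignment serves all executions.

\section{Algorithm for Linear Coalitions}\label{sec:linear}

When a constant fraction of the players collude, the leaves are bad too often for Lemma~\ref{lem:assign} to apply. We fix this by hanging a complete binary tree below each base vertex. Its levels use a $(2,1)$-gadget, which we now describe. We call the two servers the \emph{sampler} and the \emph{judge}. In this gadget, $K$ is chosen from the actual input length, so that $2^K$ is polynomial in that length.

The first step is a test that computes $\phi(y)$, for a function $\phi:\zo^m\to\zo$. It always hides $y$ from the sampler, but it hides $y$ from the judge only when $\phi(y)=1$. Let $K$ be the least power of two that is at least $20\ln m+2$, and let $\phi_1,\dots,\phi_K$ be given by Lemma~\ref{lem:basic}. For $\sigma\in\zo$, let $E_\sigma$ be the average of $H(|w|/K)$ over the vectors $w\in\zo^K$ of parity $\sigma$, where $|w|$ is the Hamming weight. We will see that $E_1>E_0$. For an error parameter $\kappa$, put
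\[
\delta=\frac{E_1-E_0}{8},\qquad R=\left\lceil\frac{K^2(m+\kappa+2)}{\delta^2}\right\rceil,\qquad L=\lceil(E_0+4\delta)R\rceil.
\]
The test is Algorithm~\ref{alg:test}.

\begin{algorithm}[ht]
\caption{\emph{Test}$(\phi,y,\kappa)$}\label{alg:test}
\begin{enumerate}
\item For $i=1,\dots,R$, independently:
\begin{enumerate}
\item Choose uniformly a string $\rho^i$ as in Algorithm~\ref{alg:basic}, an index $j_i\in\{1,\dots,K\}$, and a vector $e^i\in\zo^K$ of even parity. The vector is described by its first $K-1$ bits.
\item Send $j_i$ and $q=Q_{j_i}(y,\rho^i)$ to the sampler, who answers $\phi_{j_i}(q)$. Let $z_i$ be the XOR of this answer and $e^i_{j_i}$.
\end{enumerate}
\item Choose $M\in\F_2^{L\times R}$ uniformly. Send $W=(\rho^i,e^i)_{i\le R}$, $M$ and $Mz$ to the judge.
\item Let $p_{y',W}$ denote the distribution of $z$ given $W$ when the input is $y'$. The judge answers $0$ if there are $y'\in\zo^m$ and $z'\in\zo^R$ with
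\[
Mz'=Mz\qquad\text{and}\qquad p_{y',W}(z')\ge2^{-(E_0+\delta)R}.
\]
Otherwise the judge answers $1$. This answer is the result.
\end{enumerate}
\end{algorithm}

The second step, Algorithm~\ref{alg:pair}, makes the leak harmless. The client guesses the $K$ answers of Lemma~\ref{lem:basic} and tests the guesses in turn, stopping at the first wrong one. The judge then learns at most one query, which is uniform. All the guesses are right with probability $2^{-K}$, and this is only polynomially small.

\begin{algorithm}[ht]
\caption{The Pair Gadget, for $g:\zo^m\to\zo$ and input $x$}\label{alg:pair}
Let $K=\lceil20\ln m\rceil+2$, $U=(m+1)2^K$ and $\kappa'=m+2+\lceil\log(UK)\rceil$. With $g_j$ as in Lemma~\ref{lem:basic}, let $\phi^{(j)}(q,b)$ be $1$ if $g_j(q)=b$ and $0$ otherwise. Each test below chooses its own parameters.
\begin{enumerate}
\item Perform $U$ independent trials, as follows.
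\begin{enumerate}
\item Choose $\rho$ and bits $b_1,\dots,b_K$ uniformly.
\item For $j=1,\dots,K$, run \emph{Test}$(\phi^{(j)},(Q_j(x,\rho),b_j),\kappa')$. If an earlier test in this trial has returned $0$, replace the message to the judge by a uniform string and ignore the answer.
\item The trial \emph{succeeds} if all $K$ tests return $1$.
\end{enumerate}
\item Output $b_1\oplus\dots\oplus b_K$ from the first successful trial, or $0$ if there is none.
\end{enumerate}
\end{algorithm}

\subsection{Analysis}

We first show that parity leaves a trace in the entropy.

\begin{lemma}\label{lem:gap}
For even $K\ge2$ we have $E_1-E_0\ge2^{-K}/K^2$.
\end{lemma}
\begin{proof}
Let $\psi(i)=i\ln i$, with $\psi(0)=0$, and let $I=\sum_{i=0}^K(-1)^i\binom Ki\psi(i)$. We have
\[
H(i/K)\ln2=\ln K-\frac{\psi(i)+\psi(K-i)}{K}.
\]
Since $K$ is even, this gives
\[
E_1-E_0=-2^{1-K}\sum_{i=0}^K(-1)^i\binom KiH(i/K)=\frac{2^{2-K}}{K\ln2}\,I.
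\]
For $i>0$, integration by parts and Frullani's integral give
\[
\int_0^\infty\frac{e^{-is}-1+i(1-e^{-s})}{s^2}\,ds=i\int_0^\infty\frac{e^{-s}-e^{-is}}{s}\,ds=\psi(i).
\]
The left side also equals $\psi(i)$ when $i=0$. The alternating sum cancels the terms that are affine in $i$. Hence
\[
I=\int_0^\infty\frac{(1-e^{-s})^K}{s^2}\,ds\ge(1-Ke^{-K})\int_K^\infty\frac{ds}{s^2}\ge\frac1{2K},
\]
and the bound follows.
\end{proof}

\begin{lemma}\label{lem:test}
\emph{Test}$(\phi,y,\kappa)$ has size $\poly(m,\kappa)$ and the following properties.
\begin{enumerate}
\item The sampler's view is uniform.
\item If $\phi(y)=1$, the judge's view is within $2^{-\kappa}$ of uniform.
\item The result is $\phi(y)$, except with probability at most $2^{-\kappa}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $K\le40\ln m+4$, Lemma~\ref{lem:gap} gives $1/\delta\le\poly(m)$. This bounds the size. The first property follows from Lemma~\ref{lem:basic}.

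Define $w^i\in\zo^K$ by $w^i_j=\phi_j(Q_j(y,\rho^i))\oplus e^i_j$. By Lemma~\ref{lem:basic}, these vectors are independent and uniform among those of parity $\phi(y)$. Given $W$, the bits $z_i$ are independent, and $z_i=1$ with probability $|w^i|/K$. Thus $-\log p_{y,W}(z)$ is a sum of $R$ independent random variables, each in $[0,\log K]$ and each with mean $E_{\phi(y)}$. By Hoeffding's inequality, it exceeds its mean by more than $\delta R$ with probability at most
\begin{equation}\label{eq:hoeffding}
e^{-2\delta^2R/K^2}\le2^{-\kappa-2}.
\end{equation}
The same bound holds for deviations below the mean.

Suppose that $\phi(y)=0$. Outside the event in \eqref{eq:hoeffding}, the pair $(y,z)$ meets the judge's condition, and the result is $0$.

Suppose that $\phi(y)=1$. Fix $W$, and obtain $p'$ from $p_{y,W}$ by setting to zero all values greater than $2^{-(E_1-\delta)R}$. Let $\xi$ be the mass removed. Its average over $W$ is at most $2^{-\kappa-2}$. Two distinct vectors collide under $M$ with probability $2^{-L}$, so
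\[
\mathbb E_M\sum_{v\in\zo^L}\bigl(p'(M^{-1}v)-(1-\xi)2^{-L}\bigr)^2\le\sum_{z'}p'(z')^2\le2^{-(E_1-\delta)R}.
\]
We have $(E_1-\delta)R-L\ge3\delta R-1$ and $\delta R\ge m+\kappa+2$. By the Cauchy--Schwarz inequality, the distance of $(W,M,Mz)$ from uniform is at most
\[
2^{-\kappa-2}+2^{-(3\delta R-1)/2}\le2^{-\kappa-1}.
\]
This proves the second property.

Finally, for each $W$, at most $2^m2^{(E_0+\delta)R}$ strings $z'$ meet the judge's probability condition for some $y'$. A uniform string of $L$ bits is the hash of one of them with probability at most $2^{m-3\delta R}\le2^{-\kappa-1}$. So when $\phi(y)=1$, the result is $0$ with probability at most $2^{-\kappa}$.
\end{proof}

\begin{lemma}\label{lem:pair}
The pair gadget has size $\poly(m)$, and every set of at most one server is $2^{-m}$-safe.
\end{lemma}
\begin{proof}
There are $UK=\poly(m)$ tests, each on an input of length $\poly(m)$. This gives the size.

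We make two changes to the execution. First, the client uses the true value of each test in place of the judge's answer. Second, in every test whose true value is $1$, the judge is sent a uniform string. By Lemma~\ref{lem:test}, these changes move the joint distribution of the judge's view and the output by at most $2UK2^{-\kappa'}\le2^{-m-1}$.

Consider one trial of the changed execution. Let $J$ be the index of the first wrong guess, with $J=\infty$ if there is none. The guesses are uniform, so $J$ is independent of $\rho$ and its distribution does not depend on $x$. Every message to the judge is a fresh uniform string, except the $J$th. That message is a randomized function of $J$ and $q=Q_J(x,\rho)$, since the wrong guess is $1-g_J(q)$. Given $J$, the query $q$ is uniform. Hence the distribution of the judge's view does not depend on $x$.

A trial succeeds exactly when $J=\infty$, and its value is then $g(x)$ by Lemma~\ref{lem:basic}. All trials fail with probability $(1-2^{-K})^U\le2^{-m-1}$. This proves that the judge is $2^{-m}$-safe. In particular, the real output is wrong with probability at most $2^{-m}$.

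In the real execution, the inputs to the tests do not depend on any answers, and each test uses fresh random bits. So the sampler's view is exactly uniform, and the sampler is $2^{-m}$-safe as well.
\end{proof}

The pair gadget relies on honest answers. With an honest majority, the client can enforce them.

\begin{lemma}\label{lem:active}
Let $\Pi$ be a lookup protocol of size $S$ for $f$, whose servers are the $n$ players. There is a lookup protocol $\Pi'$ of size $\poly(S,n,\kappa)$ with the following property. Suppose that $|C|<n/2$ and that $C$ is $\eta$-safe in $\Pi$. Then for every answering strategy of $C$ in $\Pi'$ there is a distribution $\D$ such that, for all $x$, the pair (view of $C$, output) is within $\eta+2^{-\kappa}$ of $(\D,f(x))$.
\end{lemma}
\begin{proof}
Let $\F$ be the smallest field of characteristic 2 with at least $2^{\kappa+1}nS^2$ elements. Consider a call that asks player $j$ for $\phi(y)$, where $y\in\zo^m$. We replace it by the following steps, in which a long answer stands for several calls.
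\begin{enumerate}
\item For each player $i$, the client chooses $v_i\in\F^m$ and $z_i\in\pi^{-1}(1)\subseteq\F$ uniformly. Note that $z_i\ne0$.
\item It sends $y,v_1,\dots,v_n$ to player $j$, who should return $b=\phi(y)$ and the polynomials $P_i(Z)=\tilde\phi(y+Zv_i)$, each given by $m+1$ coefficients.
\item It sends $y+z_iv_i$ to player $i$, who should return the value of $\tilde\phi$ there. Check $i$ \emph{passes} if this answer is $P_i(z_i)$ and $P_i(0)=b$.
\item If more than $n/2$ checks pass, the client uses $b$ and sends the all-zero query to every player. Otherwise it asks every player for $\phi(y)$ and uses the majority answer.
\end{enumerate}
Suppose that $j\notin C$. The checks of all honest players pass, so the correct value is used. The coalition sees only independent uniform points and the all-zero query.

Suppose that $j\in C$. Then $y$ is part of the view of $C$ in $\Pi$, and all four steps can be simulated from $y$ and the strategy of $C$. A wrong value is used only if $b\ne\phi(y)$ and the check of some honest player $i$ passes. In that case $P_i$ is not the true polynomial, and it was chosen independently of $z_i$. So a wrong value is used with probability at most $2nm/|\F|$.

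Over all calls, these probabilities sum to at most $2^{-\kappa}$. If we let the client always use the correct values, the output is that of $\Pi$, and the view of $C$ is a randomized function of its view in $\Pi$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
By increasing $\kappa$ we may assume that $N$ is large. In every setting, $t\le\theta n$ for a constant $\theta\in[1/2,1)$. Take $\T(2)$, and attach to each base vertex a complete binary tree of pair gadgets, of height
\[
h=\left\lceil\log\frac{2\Lambda}{\log(1/\theta)}\right\rceil\le\log\log\log N+O(1).
\]
A base vertex is bad only if all $2^h$ leaves below it are bad. Under a random assignment, this has probability at most $\theta^{2^h}\le2^{-2\Lambda}$. Fix an assignment given by Lemma~\ref{lem:assign}. By Lemmas~\ref{lem:gadgets}, \ref{lem:tree} and~\ref{lem:pair}, every coalition of size at most $t$ is $2^{-3N}$-safe. Since $D+h\le2\log\log\log N+O(1)$, the lookup protocol has size at most
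\[
S_{D+h}=N^{a^{D+h+1}}=N^{(\log\log N)^{O(1)}}.
\]

Running it for all $\ell$ output bits gives a lookup protocol for $f$ with error at most $\ell2^{-3N}\le2^{-\kappa-2}$. In the active settings we apply Lemma~\ref{lem:active} to it, with $\kappa+2$ in place of $\kappa$. With a trusted client, the coalition is then simulated as in the proof of Theorem~\ref{thm:poly}, by sampling its view from $\D$. The error is at most $2^{-\kappa-1}$. Finally, Proposition~\ref{prop:mpc} removes the trusted client, at a polynomial cost and with a further error of at most $2^{-\kappa-1}$.
\end{proof}

We finish with the application to games. The passage from security to equilibrium is standard; see~\cite{ADGH}.

\begin{proof}[Proof of Theorem~\ref{thm:game}]
Suppose that the mediator tosses $r$ coins. Let $f$ take a type and an $r$-bit string from each player, and return the mediator's recommendations, using the XOR of the strings as the coins. The prescribed strategy is to compute $f$ securely, with one's true type and a uniform string, and then to obey the output.

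By security, every deviation of a coalition, including its final choice of actions, is matched by a behavior towards a trusted party who evaluates $f$. There the coalition chooses its inputs before it learns anything, and at least one other player supplies a uniform string. The coins are thus uniform and independent of the coalition's choices. So this behavior is a deviation in the game with the mediator, and it benefits no member. With the perfect protocol of Theorem~\ref{thm:poly}, this proves the first claim.

For the second claim, take $r=nb+\kappa+2$. There are at most $2^{nb}$ action profiles, so each of the mediator's distributions is within $2^{-\kappa-2}$ of one that can be sampled with $r$ coins. Apply Theorem~\ref{thm:linear} to the resulting $f$, with error $2^{-\kappa-2}$. Its input length is polynomial in $N$. For every type profile, the prescribed play is within $2^{-\kappa-1}$ of truthful and obedient play with the mediator. Likewise, every deviation is within $2^{-\kappa-1}$ of a deviation against the mediator. Utilities lie in $[0,1]$, so no member gains more than $2^{-\kappa}$.
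\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that the communication needed to replace a mediator has an almost polynomial bound that does not depend on how hard the mediator is to compute. For functions of $n$ bits, the bound is polynomial for coalitions of size $n^{1-o(1)}$, and it is $n^{(\log\log n)^{O(1)}}$ at the optimal thresholds.

The main open problem is to obtain a polynomial bound for linear coalitions. Our exponent grows because each of $O(\log\log\log n)$ levels raises the query length to a constant power. It would be enough to find a $(c,c-1)$-gadget of size $2^{O(c)}\poly(m)$, since a single level of such gadgets with $c=O(\log n)$ could then be placed under the root. Second, can Theorem~\ref{thm:linear} be made perfectly secure, or made to run in a constant number of rounds? Perfect security would give exact equilibria for linear coalitions when the mediator tosses few coins. Finally, for which mediators can communication below the circuit size be combined with efficient local computation?

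\end{document}
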